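# Injective holomorphic germs: Lê's conjecture in every dimension, and its failure in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the injective holomorphic germs $(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$ for every $n$. Each has corank at most one and parametrizes an equisingular family of plane branches. The case $n=2$ is Lê's conjecture. We also give an explicit injective germ $(\mathbb C^3,0)\to(\mathbb C^5,0)$ with zero differential. Hence the bound $\operatorname{corank}\le p-n$ holds for all injective germs $(\mathbb C^n,0)\to(\mathbb C^p,0)$ of a given codimension $p-n$ exactly when that codimension is $0$ or $1$. This answers a question of Peñafort Sanchis.

## 1. Introduction

Edwards and Hauenstein [EH] compute the local irreducible decomposition of a variety from the local monodromy of a generic projection. One of their examples is the Whitney umbrella. It is the image of a smooth surface and is irreducible at the origin, but it is locally reducible at points arbitrarily close to the origin.

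Which parametrized hypersurfaces are locally irreducible at *every* point? Equivalently, what are the injective holomorphic germs $(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$? A germ is called injective if it has an injective representative. Its corank is $\dim\ker df(0)$.

Equisingular families of irreducible plane curves are the obvious examples. Lê Dũng Tráng conjectured that there are no others when $n=2$, or equivalently that an injective germ $(\mathbb C^2,0)\to(\mathbb C^3,0)$ has nonzero differential. The conjecture was recorded in 1982; see [Bob, Por]. Némethi [Nem] considered the corank problem for all $n$. Peñafort Sanchis [Pen, §4] asked more generally whether an injective germ $(\mathbb C^n,0)\to(\mathbb C^p,0)$ can have corank greater than $p-n$. For $p=n$ it is classical that it cannot.

### Previous results

- Némethi proposed a proof for $n=2$ under an extra hypothesis. Keilen and Mond [KM] found a gap in it.
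- Luengo and Pichon [LP] proved Lê's conjecture for certain cyclic covers. Fernández de Bobadilla [Bob] proved it when the image contains a smooth curve through the origin.
- Peñafort Sanchis [Pen] proved $\operatorname{corank}\le p-n$ for reflection maps.
- The strongest general result is due to Portilla Cuadrado [Por]: a counterexample with $n=2$ must have order $2$, $3$ or $4$.

The paper [Por] also announces that these three orders have been excluded, by an AI-assisted argument of a different kind that is to appear separately. I have not seen that argument, and I claim no priority for the statement when $n=2$. That case is proved in full below, without using any result of [Por].

### Results

**Theorem A.** Let $n\ge1$. Every injective holomorphic germ $f:(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$ has corank at most one. More precisely, a germ $f$ is injective if and only if, in suitable source and target coordinates,
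$$f(z,s)=\bigl(z,\;s^m,\;y(z,s)\bigr),\qquad z\in\mathbb C^{n-1},\quad m\ge 1,\quad s^{m+1}\mid y, \tag{1}$$
where, for each $m$-th root of unity $\zeta\neq1$, the function $y(z,\zeta s)-y(z,s)$ is a power of $s$ times a unit.

The exponents of these powers are the characteristic exponents of the branch $s\mapsto(s^m,y(z,s))$. They do not depend on $z$, so the family is equisingular.

**Theorem B.** Put $a=xy^6-x^6y$. The map
$$\Phi(x,y,z)=\bigl(x^2,\;\;y^2,\;\;x^3+y^3+z^3,\;\;z^2+2a,\;\;z^3+3az\bigr)$$
is injective on the polydisc $|x|,|y|,|z|<\tfrac12$, and $d\Phi(0)=0$. Consequently, in every codimension $c\geq2$ there is an injective germ of corank $\lfloor 3c/2\rfloor>c$.

To my knowledge, Theorem A for $n\ge3$ and Theorem B have been neither proved nor announced before. In terms of local monodromy, Theorem A has the following consequence.

**Corollary C.** Let $(V,0)\subset\mathbb C^{n+1}$ be an irreducible hypersurface germ of multiplicity $m$ with smooth normalization. Project it linearly to $\mathbb C^n$ along a line not contained in its tangent cone. Then $V$ is locally irreducible at all points near $0$ if and only if the branch locus is empty or a smooth hypersurface. In that case the local monodromy group is generated by an $m$-cycle.

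Here the branch locus is the set of points with fewer than $m$ preimages in $V$.

### Method

For $n=2$, compose $f$ with a generic projection to $\mathbb C^2$. Let $m$ be the degree of the composite, $k$ its order, and $b$ the multiplicity of its discriminant divisor. Let $e$ be the largest multiplicity of a point on a nearby plane section of the image of $f$. We prove
$$2m-1\;\le\; b+e\;\le\;2m-k ,$$
which forces $k=1$.

The upper bound (§2) is a sharp inequality for arbitrary finite germs of the plane. The lower bound (§3) uses the knot invariant $\Upsilon$ at the parameter $2/e$. That idea is due to Feller and Krcatovich [FK], and Portilla Cuadrado applied it to this problem. Working in a blow-up improves the corresponding bound in [Por] by $r-1$, where $r$ is the number of branches of the central section.

Section 4 treats surfaces and the normal form, §5 treats higher dimensions, and §6 proves Theorem B.

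## 2. An upper bound for the discriminant

Let $\varphi=(t,x):(\mathbb C^2,0)\to(\mathbb C^2,0)$ be a finite germ of degree $m$, with target coordinates $(T,X)$. Let $k=\min(\operatorname{ord}t,\operatorname{ord}x)$, and let $J$ be the Jacobian determinant of $\varphi$.

The norm of a function germ $h$ on the source is
$$N(h)(q)=\prod_{\varphi(p)=q}h(p),$$
with preimages counted with multiplicity. It is holomorphic in $q$ and multiplicative in $h$. Its divisor is the push-forward of the divisor of $h$. Put
$$b=\operatorname{ord}N(J).$$

**Theorem 2.1.** Let $\sigma$ be an irreducible function germ vanishing at $0$, and let $e\ge1$. If $\sigma^{e-1}$ divides $J$, then
$$b+e\le 2m-k .$$

Equality holds for $\varphi(u,v)=(u^k,v^e)$ with $k\le e$. There $m=ke$ and $b=(k-1)e+(e-1)k$.

*Proof.* **Step 1: coordinates.** Let $\gamma(s)$ be the normalization of $\{\sigma=0\}$, and put $d=\operatorname{ord}(\varphi\circ\gamma)$. Then $d\ge k\cdot\operatorname{ord}\sigma\ge k$.

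Choose the linear form $T$ generically, subtract a multiple of $T$ from $X$, and reparametrize $\gamma$. We can then assume
$$\operatorname{ord}t=k,\qquad t(\gamma(s))=s^d,\qquad \operatorname{ord}x(\gamma(s))\ge d+1 .$$
Let $w$ be the weighted order on $\mathbb C\{T,X\}$ with $w(T)=d$ and $w(X)=d+1$. It satisfies $w(G)\ge d\cdot\operatorname{ord}G$ for every $G$.

Up to a unit,
$$N(\sigma)=\prod_{\zeta^d=1}\bigl(X-x(\gamma(\zeta s))\bigr),\qquad s^d=T. \tag{2}$$
Hence $\operatorname{ord}N(\sigma)=d$ and $w(N(\sigma))=d(d+1)$. Write $N(J)=N(\sigma)^{e-1}R$. Then $\operatorname{ord}R=b-(e-1)d$, so
$$w(N(J))\ \ge\ (e-1)d(d+1)+d\bigl(b-(e-1)d\bigr)\ =\ d(b+e-1). \tag{3}$$

Now choose source coordinates $(u,v)$ such that $t(u,0)$ has order $k$, as follows.

- If $d>k$, take generic linear coordinates. Formula (2), applied to the line $v=0$, gives $\operatorname{ord}N(v)=k$. Thus $w(N(v))\ge dk$.
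- If $d=k$, then $\operatorname{ord}\sigma=1$, and we take $v=\sigma$. Thus $w(N(v))=d(k+1)$.

A change of source coordinates multiplies $J$ by a unit, so it affects neither $b$ nor (3).

**Step 2: branches of $\varphi^{-1}$.** For nonzero $G\in\mathbb C\{T,X\}$ we have
$$G(s^d,cs^{d+1})=s^{w(G)}\bigl(g(c)+O(s)\bigr)$$
with $g$ a nonzero polynomial. Take $G=N(J)$, and let $c$ range over a small disc whose closure contains no zero of $g$. For small $s\neq0$, the pull-back of $\varphi$ by $(s,c)\mapsto(s^d,cs^{d+1})$ is an unramified $m$-sheeted cover of the product of a punctured disc and a disc.

This cover becomes trivial after substituting $s=r^M$, where $M=m!$. We obtain $m$ holomorphic maps $p_j(r,c)$ that list the preimages:
$$\varphi(p_j(r,c))=(r^{Md},\,c\,r^{M(d+1)}). \tag{4}$$
They tend to $0$ as $r\to0$, so they extend holomorphically across $r=0$.

Write $\operatorname{ord}_r$ for the order of vanishing along $r=0$, and define
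$$\nu_j(h)=\frac{\operatorname{ord}_r(h\circ p_j)}{M},\qquad A_j=\frac{1+\operatorname{ord}_r\det Dp_j}{M}.$$
These numbers are finite for $h\neq0$, since $p_j$ is locally biholomorphic for $r\neq 0$. By construction,
$$\nu_j(t)=d,\qquad \sum_{j=1}^m\nu_j(h)=w(N(h)).$$
The Jacobian determinant of the right side of (4) is $Md\,r^{M(2d+1)-1}$. The chain rule therefore gives
$$A_j+\nu_j(J)=2d+1. \tag{5}$$

**Step 3: a lower bound for $A_j$.** This is a standard estimate for log discrepancies (compare [FJ]), and we prove it directly. Pull back the identity $dh\wedge dv=h_u\,du\wedge dv$ by $p_j$, and compare the coefficients of $dr\wedge dc$.

On the left, each term contains exactly one derivative in $r$. So the left side has order at least $M(\nu_j(h)+\nu_j(v))-1$. The right side has order $M(\nu_j(h_u)+A_j)-1$. Hence
$$\nu_j(h)\le\nu_j(h_u)+A_j-\nu_j(v).$$
Apply this to $h=t,\partial_ut,\dots,\partial_u^{k-1}t$. Since $\partial_u^kt$ is a unit, we obtain
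$$A_j\ge \frac dk+\nu_j(v). \tag{6}$$

**Step 4: conclusion.** Sum (5) and (6) over $j$, and use (3):
$$m(2d+1)-d(b+e-1)\ \ge\ \sum_jA_j\ \ge\ \frac{md}{k}+w(N(v)).$$
Dividing by $d$ gives
$$b+e-1\ \le\ 2m-m\Bigl(\frac1k-\frac1d\Bigr)-\frac{w(N(v))}{d}.$$
If $d>k$, the right side is strictly less than $2m-k$. If $d=k$, it equals $2m-k-1$. Since $b+e$ is an integer, both cases give $b+e\le2m-k$. ∎

## 3. A lower bound for the multiplicity of cusps

Ozsváth, Stipsicz and Szabó [OSS] associate to each knot $K\subset S^3$ a function $\Upsilon_K(\tau)$, which is additive under connected sum. We need two further published facts, both for $0\le\tau\le1$.

**(U1)** [BL, Prop. 3.4 of the arXiv version]. Let $K$ be the link of an irreducible plane curve germ with semigroup $\Gamma$ and Milnor number $2g$. Then
$$\Upsilon_K(\tau)=\max_{0\le i\le 2g}\bigl(-2\,\#(\Gamma\cap[0,i))-\tau(g-i)\bigr).$$
Suppose the germ has multiplicity at most $e$, where $e\ge2$. The semigroup contains all multiples of the multiplicity, so $\#(\Gamma\cap[0,i))\ge i/e$. It follows that
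$$\Upsilon_K(2/e)=-2g/e ,$$
as observed in [Wan] and [FK].

**(U2)** [Zem, Thm. 1.1]. Let $W$ be the complex blow-up of the $4$-ball at one point. Suppose that a knot $K\subset\partial W$ bounds a smoothly and properly embedded, connected, oriented surface $S\subset W$ of genus $G$. Suppose that $S$ has intersection number $m$ with the exceptional sphere. Then
$$\Upsilon_K(\tau)\ \ge\ m\tau-2-\tau\Bigl(G+\frac{m(m-1)}2\Bigr).$$

Indeed, for a negative definite $W$ with $b_1(W)=0$, Zemke's theorem states that
$$\Upsilon_K(\tau)\ge \frac{\kappa^2+b_2(W)-2\tau\langle\kappa,[S]\rangle+2\tau[S]^2}{4}-G\tau$$
for every characteristic class $\kappa$. Here $b_2(W)=1$ and $[S]^2=-m^2$. Take the class with $\kappa^2=-9$ and $\langle\kappa,[S]\rangle=-3m$.

### Perturbations of a plane curve germ

Let $F_0\in\mathbb C\{X,Y\}$ be reduced of order $m\geq 1$, with $F_0(0,Y)$ also of order $m$. Let $\mu$ be its Milnor number. Fix a Milnor bidisc
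$$P=\{|X|\le\varepsilon,\ |Y|\le\eta\},\qquad 0<\varepsilon\ll\eta\ll1 .$$
A *small perturbation* is a holomorphic function $F$ sufficiently close to $F_0$ on a fixed neighbourhood of $P$. Put $C_F=\{F=0\}\cap P$.

The curve $C_F$ is reduced, and it meets $\partial P$ transversally inside the face $\{|X|=\varepsilon,\ |Y|<\eta\}$. Its boundary is isotopic to the link $\Lambda$ of $F_0$. We round the corners of $P$ away from these curves and regard $P$ as a smooth $4$-ball.

We use the standard fact that $C_F$ is connected and satisfies
$$\chi(C_F)=1-\mu+\sum_{q\in\operatorname{Sing}C_F}\mu(C_F,q). \tag{7}$$
To see this, take a small generic constant $c$. The smooth curve $C_{F-c}$ is diffeomorphic to the Milnor fibre of $F_0$, which is connected with Euler characteristic $1-\mu$ [Mil]. It is obtained from $C_F$ by replacing a conical neighbourhood of each singular point with the Milnor fibre of that point.

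**Theorem 3.1.** Let $F$ be a small perturbation such that $C=C_F$ is locally irreducible at every point. Let $e$ be the largest multiplicity of a point of $C$. Then
$$e\ge m-1+\chi(C).$$

*Proof.* Put $L=1-\chi(C)$. We must show that $e\ge m-L$. If $C$ is smooth, then $e=1$ and $L=\mu\ge(m-1)^2\geq m-1$, as required. So assume $e\ge2$.

Let $K_1,\dots,K_N$ be the links of the singular points of $C$. They are knots. Let $2g$ be the sum of their Milnor numbers, so that $\mu=L+2g$ by (7). Put $K=K_1\#\cdots\#K_N$.

*A surface in the blow-up.* Let $H$ be a small generic homogeneous form of degree $m$. The curve $C_{F_0+H}$ has an ordinary $m$-fold point at the origin. It is smooth elsewhere by Sard's theorem, because the forms of degree $m$ have no other common zero.

Let $S_1$ be its strict transform in the blow-up of $P$ at the origin. This is a smooth surface with boundary $\Lambda$ and no closed component. It meets the exceptional sphere positively in $m$ points. By (7),
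$$\chi(S_1)=1-\mu+(m-1)^2+(m-1)=1-\mu+m(m-1).$$

*A cobordism from $\Lambda$ to $K$.* By hypothesis, $C$ is a connected topological surface. Take Milnor balls around its singular points, and join them in a chain by thin tubes along disjoint arcs in $C$. After smoothing corners, the union is a $4$-ball $B$ in the interior of $P$. The set $C\cap B$ is a topological disc, and $C\cap\partial B$ is the connected sum $K$.

Therefore $C\setminus\operatorname{int}B$ is a smooth connected cobordism from $K$ to $\Lambda$ in $P\setminus\operatorname{int}B\cong S^3\times[0,1]$. Its Euler characteristic is $\chi(C)-1=-L$. Reflect this surface in the interval coordinate and reverse its orientation. The result is a cobordism $S_2$ from $\Lambda$ to $K$.

*The estimate.* Glue $S_2$ to $S_1$ along $\Lambda$. This gives a connected oriented surface with boundary $K$ in the blown-up ball, having intersection number $m$ with the exceptional sphere. Its genus $G$ satisfies
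$$1-2G=1-\mu+m(m-1)-L .$$
Since $\mu=L+2g$, this says that $G+m(m-1)/2=L+g$.

Take $\tau=2/e$. Additivity, (U1) and (U2) give
$$-g\tau=\Upsilon_K(\tau)\ \ge\ m\tau-2-(L+g)\tau .$$
Thus $(m-L)\tau\le2$, which is $m-L\le e$. ∎

## 4. Surfaces, and the normal form

Let $f:(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$ be injective. Then $f$ is finite, and its image $V$ is an irreducible hypersurface germ. Choose linear coordinates $(T,X,Y)$, with $T\in\mathbb C^{n-1}$, such that the $Y$-axis is not in the tangent cone of $V$. Write $f=(t,x,y)$ and $\varphi=(t,x)$.

The germ $\varphi$ is finite, say of degree $m$. Define
$$F(T,X,Y)=\prod_{\varphi(p)=(T,X)}\bigl(Y-y(p)\bigr).$$
By injectivity, $F$ has $m$ distinct roots in $Y$ over every regular value of $\varphi$. So $F$ is a reduced equation of $V$. Since $F(0,0,Y)=Y^m$ and the $Y$-axis is not in the tangent cone, both $F$ and $F_0=F(0,X,Y)$ have order $m$.

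In both proofs below, $F_0$ will be reduced. For small $\delta\in\mathbb C^{n-1}$, the function $F(\delta,\cdot,\cdot)$ is then a small perturbation of $F_0$. Call its curve $C_\delta$. The map $(x,y)$ takes
$$\widetilde C_\delta=\{t=\delta,\ |x|\le\varepsilon\}$$
homeomorphically onto $C_\delta$.

When $\widetilde C_\delta$ is smooth, this map is the normalization. In that case $C_\delta$ is locally irreducible, so Theorem 3.1 applies. The multiplicity of $C_\delta$ at the image of a point $p$ is the smaller of the vanishing orders of $x-x(p)$ and $y-y(p)$ on $\widetilde C_\delta$.

**Proposition 4.1.** If $n=2$, then $df(0)\neq0$.

*Proof.* Use the notation $J,b,k$ of §2 for $\varphi$. If $J$ is a unit there is nothing to prove. Otherwise write $J=\text{unit}\cdot\prod\sigma_i^{a_i}$, where the $\sigma_i$ define distinct irreducible curves.

Choose the linear coordinates $(T,X)$ so that $N(J)(0,X)$ has order $b$. Then $(0,X)$ is a regular value of $\varphi$ for small $X\neq0$, so $F_0$ is reduced. Also, $t$ is nonconstant on each curve $\{\sigma_i=0\}$.

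After shrinking, these curves meet only at $0$, and $dt\wedge d\sigma_i\ne0$ on $\{\sigma_i=0\}\setminus\{0\}$. So for small $\delta\neq0$, the curve $\widetilde C_\delta$ is smooth and transverse to each of them.

The function $x$ makes $\widetilde C_\delta$ an $m$-sheeted branched cover of a disc. On $\widetilde C_\delta$, the form $dx$ vanishes to the same order as $J$. Hence the ramification index is $a_i+1$ at the points of $\{\sigma_i=0\}$, and is $1$ elsewhere.

The total ramification is the intersection number of $t$ and $J$ at $0$. By the projection formula it equals $\operatorname{ord}N(J)(0,X)=b$. The Riemann–Hurwitz formula gives
$$\chi(C_\delta)=\chi(\widetilde C_\delta)=m-b.$$

Let $e$ be the largest multiplicity of a point of $C_\delta$. Theorem 3.1 gives
$$b+e\ge2m-1.$$
The multiplicity of a point is at most the ramification index of $x$ there. So $e\le a_i+1$ for some $i$, and $\sigma_i^{e-1}$ divides $J$. Theorem 2.1 gives
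$$b+e\le2m-k.$$
Therefore $k=1$, and $df(0)\neq0$. ∎

The next statement is known for surfaces (see [Bob]). Theorem 3.1 gives a short proof in all dimensions.

**Proposition 4.2.** An injective germ $f:(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$ of corank at most one has the form described in Theorem A. Conversely, every germ of that form is injective.

*Proof.* An immersion has the form (1) with $m=1$ and $y=0$. So assume that the corank is one.

The image of $df(0)$ lies in the tangent cone of $V$, so it does not contain the $Y$-axis. Thus $d\varphi(0)$ has rank $n-1$. Choose the linear coordinates $(T,X)$ so that $t$ is a submersion, and take source coordinates $(z,s)$ with $t=z$. Then $x(0,s)$ has order $m\ge2$. Each $(0,X)$ with small $X\ne0$ is a regular value of $\varphi$, so $F_0$ is reduced.

For all small $z$, the curve $\widetilde C_z$ is a disc. By Theorem 3.1, the curve $C_z$ has a point of multiplicity at least $m$. So there is a point $s_z$ at which both $x(z,s)-x(z,s_z)$ and $y(z,s)-y(z,s_z)$ vanish to order at least $m$.

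The function $\partial_sx(z,\cdot)$ has exactly $m-1$ zeros in the disc, counted with multiplicity. All of them must equal $s_z$. Thus $s_z$ is the mean of the roots of a Weierstrass polynomial, and it is holomorphic in $z$.

Put $x_0(z)=x(z,s_z)$. Then $x-x_0(z)$ is $(s-s_z)^m$ times a unit. Taking an $m$-th root of this function as the new coordinate $s$, we get
$$x=x_0(z)+s^m,\qquad y=y_0(z)+y_m(z)s^m+O(s^{m+1}). \tag{8}$$
Now replace $X$ by $X'=X-x_0(T)$, and $Y$ by $Y-y_0(T)-y_m(T)X'$. This gives (1).

Finally, a germ of the form (1) is injective exactly when, for each $m$-th root of unity $\zeta\neq1$, the function $y(z,\zeta s)-y(z,s)$ has no zero near the origin off $\{s=0\}$. This holds exactly when that function is a power of $s$ times a unit. ∎

## 5. All dimensions

We use two classical facts. Let $U$ be a ball about $0$ in $\mathbb C^n$ with $n\ge3$, and put $U^*=U\setminus\{0\}$.

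**(E)** Holomorphic functions on $U^*$ extend to $U$, and $H^1(U^*,\mathcal O)=0$.

**(D)** A holomorphic $(n+1)\times n$ matrix on $U$ that has rank $n$ on $U^*$ also has rank $n$ at $0$. This is because the locus where such a matrix has rank less than $n$ has codimension at most $2$ at each of its points.

*Proof of Theorem A.* By Proposition 4.2, it suffices to bound the corank. The case $n=1$ is trivial, and $n=2$ is Proposition 4.1. Let $n\ge3$, and assume the theorem in dimension $n-1$.

**Step 1: germs with nonzero differential.** An injective germ with nonzero differential can be written as $(z_1,g(z_1,z'))$. The germ $g(0,\cdot):(\mathbb C^{n-1},0)\to(\mathbb C^n,0)$ is injective and has the same corank. By induction, this corank is at most one.

It remains to rule out an injective $f$ with $df(0)=0$. Such an $f$ is constant on any irreducible curve in the analytic set $\{df=0\}$. By injectivity, $0$ is an isolated point of that set. So on a small punctured ball $U^*$, the germ of $f$ at every point has the form (1), with $m$ depending on the point.

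**Step 2: the ramification divisor.** Let $\mathcal I$ be the ideal sheaf generated by the maximal minors of $df$, and let
$$\mathcal Q=\Omega^1_U\Big/\sum_j\mathcal O\,df_j .$$
Neither depends on the choice of source or target coordinates. At a point $p\in U^*$, the form (1) gives
$$\mathcal I_p=(s^{m-1}),\qquad \mathcal Q_p=\bigl(\mathcal O_p/(s^{m-1})\bigr)\,ds. \tag{9}$$

Let $\rho$ be a greatest common divisor of the minors in $\mathcal O_0$. After shrinking $U$, we have $\mathcal I=\rho\,\mathcal I'$, where the zero set of $\mathcal I'$ has codimension at least $2$. By (9), the ideal $\mathcal I'$ is locally principal on $U^*$. Hence
$$\mathcal I'=\mathcal O\quad\text{on }U^*. \tag{10}$$
If $\rho(0)\neq0$, then $f$ is an immersion on a punctured ball, and (D) contradicts $df(0)=0$. So $\rho(0)=0$.

**Step 3: a nonvanishing vector field.** Let $\sigma$ be the squarefree part of $\rho$. After shrinking $U$, it is a reduced equation of $\{\rho=0\}$ at every point.

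At a point $p\in U^*$ of this hypersurface, $\sigma$ is a unit times the coordinate $s$ in (9). So $d\sigma$ generates $\mathcal Q_p$. At the other points of $U^*$, both $\mathcal Q$ and $\mathcal O/(\rho)$ vanish. Thus $h\mapsto h\,d\sigma$ is an isomorphism $\mathcal O/(\rho)\to\mathcal Q$ over $U^*$. Its inverse gives a homomorphism over $U^*$,
$$\lambda:\Omega^1\to\mathcal O/(\rho),\qquad \lambda(d\sigma)=1,\quad\lambda(df_j)=0 .$$

Let $u_1,\dots,u_n$ be coordinates on $U$. Apply (E) to the exact sequence
$$0\to\mathcal O\xrightarrow{\ \rho\ }\mathcal O\to\mathcal O/(\rho)\to0 .$$
It shows that each section $\lambda(du_i)$ lifts to a holomorphic function $\xi_i$ on $U$. Put $\xi=\sum\xi_i\,\partial/\partial u_i$.

The functions $\xi(\sigma)-1$ and $\xi(f_j)$ are divisible by $\rho$ on $U^*$, and therefore on $U$ by (E). Since $\rho(0)=0$, we get $\xi(\sigma)(0)=1$. In particular, $\xi(0)\neq0$.

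**Step 4: conclusion.** Choose new coordinates near $0$ in which $\xi=\partial/\partial u_n$. Then
$$\Bigl(\frac{\partial f}{\partial u_1},\ \dots,\ \frac{\partial f}{\partial u_{n-1}},\ \frac1\rho\frac{\partial f}{\partial u_n}\Bigr)$$
is a holomorphic $(n+1)\times n$ matrix whose maximal minors generate $\mathcal I'$. By (10) and (D), it has rank $n$ at $0$. So its first $n-1$ columns are independent at $0$. This contradicts $df(0)=0$. ∎

By Mumford's theorem [Mum], a reduced surface germ in $\mathbb C^3$ whose link is homeomorphic to $S^3$ is the image of an injective germ from $(\mathbb C^2,0)$; see [Bob, Fact 1]. Theorem A therefore includes Lê's conjecture in its original topological form.

*Proof of Corollary C.* The case $m=1$ is trivial, so let $m\ge2$. Suppose that $V$ is locally irreducible at all points near $0$. Then its normalization is injective, and has corank one by Theorem A. The proof of Proposition 4.2 applies to the given projection. By (8) and injectivity, the branch locus is the smooth hypersurface $X=x_0(T)$.

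Conversely, suppose that the branch locus is a smooth hypersurface. The local fundamental group of its complement is generated by a small loop around any one of its points. Since $(V,0)$ is irreducible, this loop acts as an $m$-cycle. So above each point of the branch locus there is a single point of $V$, and $V$ is irreducible there. At all other points $V$ is smooth. ∎

## 6. Codimension two

*Proof of Theorem B.* Every component of $\Phi$ has order at least two, so $d\Phi(0)=0$.

Suppose that $\Phi(x,y,z)=\Phi(x',y',z')$, with both points in the polydisc. Then $x'=\pm x$ and $y'=\pm y$. Put
$$a'=a(x',y'),\qquad w=z-z',\qquad q=z^2+zz'+z'^2 .$$
Expanding both sides verifies the identity
$$4\bigl[(z^3+3az)-(z'^3+3a'z')\bigr]-3(z+z')\bigl[(z^2+2a)-(z'^2+2a')\bigr]=w^3+6w(a+a').$$
Both brackets vanish, so
$$w\,\bigl(w^2+6(a+a')\bigr)=0. \tag{11}$$
Also $|q|\le3/4$, so $|3xq^2|$ and $|3yq^2|$ are at most $27/32$. There are four cases.

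1. **$x'=x$ and $y'=y$.** The third and fourth components give $z^3=z'^3$ and $z^2=z'^2$. Hence $z=z'$, and the two points coincide.

2. **$x'=-x\ne0$ and $y'=y$.** The third component gives $2x^3=-wq$, so $w\neq0$. Here $a+a'=-2x^6y$. By (11),
$$w^2=12x^6y=3yq^2w^2 .$$
Thus $3yq^2=1$, which is impossible.

3. **$x'=x$ and $y'=-y\neq0$.** Now $2y^3=-wq$, so $w\ne0$, and $a+a'=2xy^6$. By (11), $w^2=-3xq^2w^2$. Thus $3xq^2=-1$, which is impossible.

4. **$x'=-x\neq0$ and $y'=-y\neq0$.** Here $a'=-a$, so (11) gives $w=0$. The fourth component then gives $a=0$, and the third gives $x^3+y^3=0$. Thus $y^6=x^6$, and $0=a=x^6(x-y)$. So $x=y$ and $2x^3=0$, a contradiction.

Hence $\Phi$ is injective on the polydisc.

For codimension $c\ge2$, take the product of $\lfloor c/2\rfloor$ copies of $\Phi$, together with one copy of $s\mapsto(s^2,s^3)$ if $c$ is odd. This germ is injective and has codimension $c$. Its differential is zero, and its source has dimension $\lfloor3c/2\rfloor$. ∎

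The largest corank of an injective germ is therefore $0$ in codimension $0$, is $1$ in codimension $1$, and is at least $3$ in codimension $2$. I do not know whether it is finite in codimension $2$.
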